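# The Kohno–Drinfeld theorem for the rational qKZ equation of a simple Lie algebra

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the monodromy of the rational qKZ equation for an arbitrary simple Lie algebra $\mathfrak g$ and arbitrary finite-dimensional modules over its Yangian. The transition functions between asymptotic solutions are the $R$-matrices of the quantum loop algebra $U_q(L\mathfrak g)$. This was conjectured by Frenkel and Reshetikhin, and proved for $\mathfrak{sl}_2$ evaluation modules by Tarasov and Varchenko. We also show that the Gautam–Toledano Laredo equivalence is a tensor equivalence for the standard coproducts.

## 1. Introduction

This paper determines the monodromy of the rational quantized Knizhnik–Zamolodchikov (qKZ) equation for every simple Lie algebra $\mathfrak g$. Let $V_1,\dots,V_n$ be finite-dimensional modules over the Yangian $Y=Y_\hbar(\mathfrak g)$, with $\hbar\notin\mathbb Q$. The equation is the system
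$$
\begin{aligned}
\Phi(s-e_m)={}&R_{m,m-1}(s_m-s_{m-1}-1)\cdots R_{m,1}(s_m-s_1-1)\,e^{-\mu_m}\\
&\times R_{m,n}(s_m-s_n)\cdots R_{m,m+1}(s_m-s_{m+1})\,\Phi(s),\qquad m=1,\dots,n,
\end{aligned}\tag{1.1}
$$
for a function of $s\in\mathbb C^n$ with values in $\operatorname{End}(V_1\otimes\dots\otimes V_n)$. Here $e_m$ are the unit vectors, $R_{lm}$ is the $R$-matrix of $Y$ in the factors $l,m$, and $\mu_m$ is an element $\mu$ of the Cartan subalgebra acting in the $m$-th factor.

Each ordering $\tau$ of the real parts of $s_1,\dots,s_n$ gives an asymptotic zone and a solution $\Phi_\tau$ with prescribed behaviour there. The ratios of these solutions depend only on $\zeta_m=e^{2\pi\iota s_m}$, where $\iota=\sqrt{-1}$, and are called transition functions. Frenkel and Reshetikhin [FR] conjectured that they are given by the $R$-matrix of $U_q(L\mathfrak g)$ with $q=e^{\pi\iota\hbar}$. This is a difference analogue of the Kohno–Drinfeld theorem.

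Tarasov and Varchenko [TV] proved this for evaluation Verma modules of $\mathfrak{sl}_2$ and $0<\operatorname{Im}\mu<2\pi$, using hypergeometric integrals. Their solutions were extended to irreducible $\mathfrak{sl}_2$-modules in [MV]. For general $\mathfrak g$, Gautam and Toledano Laredo constructed a functor $\Gamma$ from non-congruent $Y$-modules to $U_q(L\mathfrak g)$-modules [GTL1]. They proved the conjecture for the *abelian* equation, in which $R$ is replaced by its diagonal Gauss factor [GTL2]. That paper announces the full statement and records an announcement by Okounkov for simply-laced $\mathfrak g$; we know of no published proof. The multiplicative analogue for Nakajima varieties is treated in [AO].

We prove the conjecture. To every finite-dimensional $Y$-module $V$ we attach a $U_q(L\mathfrak g)$-module $V^q$ on the same space, isomorphic to $\Gamma(V)$ when $V$ is non-congruent. For zones that differ by a transposition of neighbours $l<m$ we show that
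$$
\Phi_\tau=\Phi_{\tau'}\,\mathcal R_{lm}(\zeta_l/\zeta_m),
$$
where $\mathcal R_{lm}$ is the $R$-matrix of $V_l^q\otimes V_m^q$. This holds when $0<\operatorname{Im}\alpha(\mu)<2\pi$ for all positive roots $\alpha$ (Theorem 4.3), and when $\mu=0$ (Theorem 4.5). It covers the universal $R$-matrix on arbitrary modules if $|q|\ne1$, and the normalized rational $R$-matrix on simple modules for all $\hbar\notin\mathbb Q$.

We also show that the meromorphic tensor structure on $\Gamma$ proposed in [GTL2, §2.13] is regular at $s=0$ on the categories where $\Gamma$ is an equivalence. Hence $\Gamma$ is a tensor equivalence for the standard coproducts (Corollary 3.8).

No integral representation of solutions is used. We solve the trigonometric Casimir equation in $\mu$ [TL] by a power series, and multiply the result by a triangular factor of $\mathcal R$. This factor cancels the poles in $s$, and Liouville's theorem identifies the product with the asymptotic solution. The comparison of these two kinds of solutions is the additive counterpart of the pole subtraction in [AO].

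We do not treat rational $\hbar$, nonzero $\mu$ on the boundary of the above domain, or infinite-dimensional modules. In particular, the Verma modules of [TV] are not themselves covered.

Sections 2–4 contain definitions and statements. Section 5 illustrates the cancellation of poles in the simplest case. Sections 6 and 7 contain the proofs.

## 2. $R$-matrices and the qKZ connection

### *The Yangian*

Identify the Cartan subalgebra $\mathfrak h$ with $\mathfrak h^*$ by the invariant form with $(\alpha_i,\alpha_i)=2d_i$, the $d_i$ being coprime integers. Let $Q\supset Q_+$ be the root lattice and its positive cone. For $\alpha>0$ choose root vectors with $(x_\alpha^+,x_\alpha^-)=1$. Let $\Omega$ be the Casimir tensor and $\Omega_{\mathfrak h}$ its Cartan part.

All modules are finite-dimensional. "Almost all" means outside a countable union of points or hyperplanes. An operator on $V\otimes W$ has *degree* $\beta$ if it adds $\beta$ to the weight of $V$. It is *lower unitriangular* if it differs from $1$ by terms with degrees in $-Q_+\setminus0$, and *upper unitriangular* if the degrees lie in $Q_+\setminus0$.

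We follow the conventions of [GTLW]. The currents $\xi_i(u),x_i^\pm(u)$ of $Y$ act on a module $V$ by rational functions. Define a linear map $T:\mathfrak h\to Y$ by $T(\alpha_i)=\xi_{i,1}-\hbar\xi_{i,0}^2/2$. Then
$$
[T(h),x^\pm_{i,r}]=\pm\alpha_i(h)x^\pm_{i,r+1},\qquad
\Delta T(h)=T(h)\otimes1+1\otimes T(h)-\hbar\sum_{\alpha>0}\alpha(h)\,x_\alpha^-\otimes x_\alpha^+ .\tag{2.1}
$$
Replacing $u$ by $u-s$ in the currents gives a module $V(s)$, on which $T(h)$ acts as $T(h)+sh$. Replacing $u$ by $pu$ gives a $Y_{\hbar/p}(\mathfrak g)$-module $V^p$. This rescaling amounts to changing the step in (1.1).

Let $\sigma_i(V)$ be the set of poles of $x_i^\pm(u)$; it contains the poles of $\xi_i(u)$. Let $\sigma(V)$ be the set of poles of all $x_i^\pm(u)$ and $\xi_i(u)^{\pm1}$. A set is *non-congruent* if no two of its points differ by a nonzero integer. The module $V$ is *non-congruent* if every $\sigma_i(V)$ is.

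The Drinfeld tensor product $V\otimes_sW$ [GTL2] is defined by $\xi_i(u)\mapsto\xi_i(u-s)\otimes\xi_i(u)$ and
$$
\begin{aligned}
x_i^+(u)&\mapsto x_i^+(u-s)\otimes1+\frac1{2\pi\iota}\oint\frac{\xi_i(v-s)\otimes x_i^+(v)}{u-v}\,dv,\\
x_i^-(u)&\mapsto 1\otimes x_i^-(u)+\frac1{2\pi\iota}\oint\frac{x_i^-(v-s)\otimes\xi_i(v)}{u-v}\,dv .
\end{aligned}\tag{2.2}
$$
The first contour encloses only $\sigma_i(W)$, and the second only $\sigma_i(V)+s$.

### *The $R$-matrix of the Yangian*

Put $\Lambda=\sigma(W)-\sigma(V)+\tfrac12\hbar\mathbb Z$.

**(2.3) Theorem** [GTL2], [GTLW]. *There are two meromorphic functions $R^\uparrow(s),R^\downarrow(s)$ with values in $\operatorname{End}(V\otimes W)$, natural in $V,W$ and compatible with shifts, with the following properties.*

a) *Followed by the flip, each is a module map $V(s)\otimes W\to W\otimes V(s)$. Each satisfies $R_{U\otimes V,W}=R_{U,W}R_{V,W}$ and $R_{U,V\otimes W}=R_{U,W}R_{U,V}$. Moreover $R^\uparrow(s)^{-1}=R^\downarrow_{21}(-s)$.*

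b) *Each factors as $R^+R^0R^-$, and only $R^0$ depends on the arrow. The factor $R^-(s)=1+\hbar s^{-1}\sum_\alpha x_\alpha^-\otimes x_\alpha^++O(s^{-2})$ is rational and lower unitriangular, and is a module map $V(s)\otimes W\to V\otimes_sW$. Also $R^+(s)=R^-_{21}(-s)^{-1}$.*

c) *The factor $R^0(s)$ lies in the commutative algebra generated by the $\xi_{i,r}$ in both factors, and intertwines (2.2) with its opposite. For a positive integer $\ell$,*
$$
R^{0,\uparrow}(s)=\prod_{k\ge0}\mathcal A(s+k\ell\hbar)^{-1},\qquad R^{0,\downarrow}(s)=\prod_{k\ge1}\mathcal A(s-k\ell\hbar),
$$
*where $\mathcal A(s)=1-\ell\hbar^2\Omega_{\mathfrak h}s^{-2}+O(s^{-3})$ is rational, and is regular and invertible outside $\Lambda$.*

By (2.2) and b),
$$
\sigma_i(V(s)\otimes W)\subset(\sigma_i(V)+s)\cup\sigma_i(W)\tag{2.4}
$$
for almost all $s$. It then holds for all $s$, because the generators act polynomially in $s$. The same is true for $\sigma$.

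By c), $R^\uparrow$ and $R^\downarrow$ have a common asymptotic expansion in $1/s$ away from the rays $-\hbar\mathbb R_+$ and $\hbar\mathbb R_+$ respectively. Let $R^*=R^\uparrow$ if $\operatorname{Re}\hbar\ge0$, and $R^*=R^\downarrow$ otherwise. Summing logarithms in c) gives, uniformly in a right half-plane,
$$
R^*(s)=1+\hbar\Omega/s+O((\operatorname{Re}s)^{-2}),\qquad R^{0,*}(s)=1+\hbar\Omega_{\mathfrak h}/s+O((\operatorname{Re}s)^{-2}).\tag{2.5}
$$

### *The qKZ connection*

We study (1.1) in two cases. In both, $R_{lm}$ is specified for $l<m$, and $R_{ml}(s)=R_{lm}(-s)^{-1}$.

**(U)** $\operatorname{Im}\hbar\ne0$ and the $V_m$ are arbitrary. Then $R_{lm}=R^\uparrow$ if $\operatorname{Im}\hbar>0$, and $R_{lm}=R^\downarrow$ otherwise.

**(N)** The $V_m$ are simple, with highest weights $\lambda_m$. Then $R_{lm}$ is $R^*$ divided by its eigenvalue on the product of highest vectors. This is Drinfeld's rational $R$-matrix [Dr].

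Write $\Omega^{lm},\Omega_{\mathfrak h}^{lm}$ for $\Omega,\Omega_{\mathfrak h}$ acting in the factors $l,m$. In case (N) we subtract $(\lambda_l,\lambda_m)$ from both.

The proofs also use the *reference system*, in which $R_{lm}=R^*$ for $l<m$. Put $A=V_1(s_1)\otimes\dots\otimes V_m(s_m)$, and let $B$ be the product of the remaining factors. Composing the first $m$ shifts shows that the reference system is equivalent to
$$
\Phi(s-e_1-\dots-e_m)=e^{-\mu_1-\dots-\mu_m}R^*_{A,B}(0)\,\Phi(s),\qquad m=1,\dots,n.\tag{2.6}
$$

### *The quantum loop algebra*

Let $X^\pm_{i,k}$ be the loop generators of $U_q(L\mathfrak g)$, and $q_i=q^{d_i}$. We use the coproduct of [Da], for which $\Delta X^+_{i,0}=X^+_{i,0}\otimes1+K_i\otimes X^+_{i,0}$.

There is again a Drinfeld product $\mathcal V\otimes_\zeta\mathcal W$ [GTL2]. On it, $X^+_{i,0}$ acts as $X^+_{i,0}\otimes1$ plus an operator of degree $0$. This operator is rational in $\zeta$. It is regular at $0$, at $\infty$, and outside the ratios of the poles of the currents of $\mathcal W$ and $\mathcal V$.

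**(2.7) Theorem** [Da], [KT], [EKP]; see also [Z]. *On $\mathcal V(\zeta)\otimes\mathcal W$ the universal $R$-matrix is a power series $\mathcal R(\zeta)=\mathcal R^+\mathcal R^0\mathcal R^-$, where $\mathcal R^0$ has degree $0$ and $\mathcal R^0(0)=q^{-\Omega_{\mathfrak h}}$. Up to the factor $q^{-\Omega_{\mathfrak h}}$, its coefficients are polynomials in the generators, regular in $q$ away from roots of unity.*

a) *$\mathcal R^+$ and $\mathcal R^-$ are rational, and are upper and lower unitriangular respectively. The factor $\mathcal R^-$ is a module map $\mathcal V(\zeta)\otimes\mathcal W\to\mathcal V\otimes_\zeta\mathcal W$.*

b) *$\mathcal R^-$ is an ordered product of $q$-exponentials of operators $\zeta^kZ_{k,\alpha}$, where $k\ge1$, $\alpha>0$, and $Z_{k,\alpha}$ has degree $-\alpha$. Its part of degree $-\alpha_i$ is $(q_i^{-1}-q_i)\sum_{k\ge1}\zeta^kX^-_{i,k}\otimes X^+_{i,-k}$.*

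**(2.8) Theorem** [GTL1], [GTL2]. *Let $V,W$ be non-congruent, and $\zeta=e^{2\pi\iota s}$.*

a) *The operators $X^\pm_{i,k}=c_i\oint e^{2\pi\iota ku}g_i^\pm(u)x_i^\pm(u)\,du$ make the space $V$ a $U_q(L\mathfrak g)$-module $\Gamma(V)$ with the same weights. Here $g_i^\pm(u)$ is the regularized product $\prod_{m\ge1}\xi_i(u\pm m)$, and $c_i$ is holomorphic in $\hbar$. The contour encloses $\sigma_i(V)$ and none of its nonzero integer translates.*

b) *$\Gamma$ is a functor preserving simplicity, and $\Gamma(V(s))=\Gamma(V)(\zeta)$. The poles of the currents of $\Gamma(V)$ lie in $e^{2\pi\iota\sigma(V)}$.*

c) *For almost all $s$, the operator $J^0(s)=\lim_NN^{-\hbar\Omega_{\mathfrak h}}\prod_{k=1}^NR^{0,*}(s+k)$ is an isomorphism $\Gamma(V)\otimes_\zeta\Gamma(W)\to\Gamma(V\otimes_sW)$.*

d) *If $\operatorname{Im}\hbar\neq0$ and the arrow is chosen as in (U), then $\lim_N\prod_{|k|\le N}R^0(s+k)=\mathcal R^0(\zeta)$ on $\Gamma(V)\otimes\Gamma(W)$.*

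## 3. The Casimir connection and module structures

### *The Casimir connection*

Consider the following equations for a function of $\mu\in\mathfrak h$ with values in $\operatorname{End}V$:
$$
\partial_h\Psi=\mathsf A_V(h)\Psi,\qquad \mathsf A_V(h)=T(h)-\hbar\sum_{\alpha>0}\frac{\alpha(h)}{e^{\alpha(\mu)}-1}\,x_\alpha^-x_\alpha^+ .\tag{3.1}
$$
Up to closed terms in $U\mathfrak h$, this closed one-form is $-\frac12$ times the form of the trigonometric Casimir connection. It is therefore flat [TL]. It is regular on the convex domain
$$
D=\{\mu:\ 0<\operatorname{Im}\alpha(\mu)<2\pi\ \text{ for all }\alpha>0\}.
$$
Let $P_V(\mu,\mu')$ denote parallel transport from $\mu'$ to $\mu$ in $D$. By (2.1),
$$
\mathsf A_{V\otimes W}(h)=\mathsf A_V(h)\otimes1+1\otimes \mathsf A_W(h)-\hbar\sum_{\alpha>0}\alpha(h)\,\frac{x_\alpha^-\otimes x_\alpha^++e^{-\alpha(\mu)}x_\alpha^+\otimes x_\alpha^-}{1-e^{-\alpha(\mu)}}.\tag{3.2}
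$$
Conjugation by $e^{\mu_1}$ turns this expression into its opposite. Hence $e^{-\mu_1}R(s)$ takes solutions of (3.1) for $V(s)\otimes W$ to solutions for $V(s-1)\otimes W$, as observed in [TL].

Call $V$ *generic* if $1$ does not belong to the $\mathbb Q$-span $L(V)$ of $\hbar$, $\sigma(V)$ and the eigenvalues of the $T(\alpha_i)$. The module $V^p$ is generic for almost all $p$. If $V\oplus W$ is generic, then so is $V(s)\otimes W$ for almost all $s$.

For generic $V$, the system (3.1) has a unique solution
$$
\Psi_V=H_V\,e^{T(\mu)},\qquad H_V=\sum_{\gamma\in Q_+}H_\gamma e^{-\gamma(\mu)},\qquad H_0=1.
$$
Its coefficients are found from the recursion
$$
\big(\gamma(h)+\operatorname{ad}T(h)\big)H_\gamma=\hbar\sum_{\alpha>0}\sum_{k\ge1}\alpha(h)\,x_\alpha^-x_\alpha^+H_{\gamma-k\alpha},\tag{3.3}
$$
with $h$ rational and strictly dominant. The series converges when all $\operatorname{Re}\alpha_i(\mu)$ are large, and $\Psi_V$ continues to $D$.

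The operator on the left of (3.3) can be singular for a non-congruent module. Such resonances do not produce poles.

**(3.4) Proposition.**

a) *If $V$ is non-congruent, then $\Psi_{V^p}$ is holomorphic at $p=1$. We denote its value by $\Psi_V$.*

b) *If $V\oplus W$ is generic and every set $(\sigma_i(V)+s_0)\cup\sigma_i(W)$ is non-congruent, then $\Psi_{V(s)\otimes W}$ is holomorphic at $s_0$.*

**(3.5) Theorem.** *Let $V$ be any $Y$-module and $\mu\in D$. Transport the action on $\Gamma(V^p)$ by $\Psi_{V^p}(\mu)$. As $p\to1$ through almost all real values, this action tends to a $U_q(L\mathfrak g)$-module structure $V^q$ on the space $V$, functorial in $V$. If $V$ is non-congruent, then $\Psi_V(\mu):\Gamma(V)\to V^q$ is an isomorphism.*

The modules $V^q$ for different $\mu$ are identified by $P_V$.

### *The tensor structure*

For non-congruent $V,W$ put
$$
I(s)=R^-(s)^{-1}J^0(s)\,\mathcal R^-(\zeta):\ \Gamma(V)(\zeta)\otimes\Gamma(W)\to\Gamma(V(s)\otimes W).\tag{3.6}
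$$
This is an isomorphism of modules for almost all $s$. It was introduced in [GTL2, §2.13] and studied in [GTLW, §9]. In general it has poles.

**(3.7) Theorem.** *Suppose that every set $(\sigma_i(V)+s_0)\cup\sigma_i(W)$ is non-congruent, and that $s_0+k\notin\Lambda$ for all integers $k\geq1$. Then $I(s)$ is holomorphic and invertible at $s_0$.*

Let $\Pi\subset\mathbb C$ be non-congruent and stable under shifts by $\pm\hbar/2$. Let $\mathcal C_\Pi$ be the category of modules with $\sigma(V)\subset\Pi$; it is closed under tensor products by (2.4). By [GTL1], $\Gamma$ is an equivalence of $\mathcal C_\Pi$ with the category of $U_q(L\mathfrak g)$-modules whose composition factors have Drinfeld roots in $e^{2\pi\iota\Pi}$.

**(3.8) Corollary.** *The maps $I(0)$ make $\Gamma|_{\mathcal C_\Pi}$ a tensor equivalence for the standard coproducts.*

## 4. Asymptotic solutions to the qKZ equation

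Let $\tau$ be a permutation. We say that $s\to\infty$ *in the zone* $\tau$ if every $\operatorname{Re}(s_{\tau_j}-s_{\tau_{j+1}})\to+\infty$ while $\operatorname{Im}s$ stays bounded. Put
$$
E_\tau(s)=e^{s_1\mu_1+\dots+s_n\mu_n}\prod_{j<k}(s_{\tau_j}-s_{\tau_k})^{-\hbar\Omega_{\mathfrak h}^{\tau_j\tau_k}} .\tag{4.1}
$$

**(4.2) Theorem.** *In cases (U) and (N), equation (1.1) has a unique solution $\Phi_\tau$, meromorphic in $s$ and holomorphic in $\mu\in D$, such that $\Phi_\tau=(1+o(1))E_\tau$ in the zone $\tau$ for every $\mu\in D$.*

Let $\mathcal R_{lm}(\zeta)$ be the universal $R$-matrix on $V_l^q(\zeta)\otimes V_m^q$. In case (N), divide it by its eigenvalue on the product of highest vectors.

**(4.3) Theorem.** *Let $l=\tau_j<m=\tau_{j+1}$, and let $\tau'$ be obtained from $\tau$ by exchanging $l$ and $m$. The series $\mathcal R_{lm}$ converges near $0$ and continues meromorphically to $\mathbb C$, and*
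$$
\Phi_\tau(s)=\Phi_{\tau'}(s)\,\mathcal R_{lm}(\zeta_l/\zeta_m).
$$

The main step is an explicit formula for two factors.

**(4.4) Theorem.** *Let $V\oplus W$ be generic and $\mu\in D$. The function*
$$
\widetilde\Phi(s)=\Psi_{V(s)\otimes W}\,I(s)\,(\Psi_V\otimes\Psi_W)^{-1}
$$
*satisfies $\widetilde\Phi(s-1)=e^{-\mu_1}R^*(s)\widetilde\Phi(s)$. It equals $(1+o(1))s^{-\hbar\Omega_{\mathfrak h}}e^{s\mu_1}$ as $\operatorname{Re}s\to+\infty$ with $\operatorname{Im}s$ bounded.*

For $\mu=0$ the asymptotics are governed by $\Omega^{\rm tot}=\sum_{l<m}\Omega^{lm}$.

**(4.5) Theorem.** *Let $\mu=0$. In cases (U) and (N), equation (1.1) has a meromorphic solution $\Phi^0_\tau$ with the following property. For every $a\in\mathbb Z^n$ with $a_{\tau_1}>\dots>a_{\tau_n}$ there is a constant invertible operator $C_a$ such that, for all $b\in\mathbb C^n$,*
$$
\Phi_\tau^0(b+ta)\sim\Big(1+\sum_{k\ge1}f_k(b)\,t^{-k}\Big)\,t^{-\hbar\Omega^{\rm tot}}C_a\qquad\text{as the integer }t\to+\infty .
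$$
*Such a solution is unique up to a constant right factor. These factors can be chosen so that $\Phi^0_\tau=\Phi^0_{\tau'}\mathcal R_{lm}(\zeta_l/\zeta_m)$ for all $\tau,\tau'$ as in Theorem 4.3. Here the modules $V_m^q$ are taken at any fixed point of $D$.*

## 5. The simplest case

Let $\mathfrak g=\mathfrak{sl}_2$ and $V=W=\mathbb C^2$, with $\sigma_1(V)=\{0\}$. Use the basis $v_+\otimes v_-,\ v_-\otimes v_+$ of the zero weight space, and divide $J^0$ by its eigenvalue on $v_+\otimes v_+$. Writing $s!$ for Euler's gamma function at $s+1$, we have
$$
R^-=\begin{pmatrix}1&0\\ \frac\hbar s&1\end{pmatrix},\qquad
J^0=\begin{pmatrix}\frac{s!}{(s-\hbar)!}&0\\0&\frac{(s+\hbar)!}{s!}\end{pmatrix},\qquad
\mathcal R^-=\begin{pmatrix}1&0\\ \frac{(q^{-1}-q)\zeta}{1-\zeta}&1\end{pmatrix}.
$$
The off-diagonal entry of $I(s)$ is
$$
-\frac\hbar s\,\frac{s!}{(s-\hbar)!}+\frac{(q^{-1}-q)\zeta}{1-\zeta}\,\frac{(s+\hbar)!}{s!}.
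$$
The two poles at $s=0$ cancel by the reflection formula, as Theorem 3.7 predicts. The poles at $s=1,2,\dots$ remain. They disappear from $\widetilde\Phi$, because the qKZ equation carries regularity from $s=0$ to these points.

## 6. Cancellation of poles

The next lemma is a variant of the uniqueness argument for Lusztig's quasi-$R$-matrix [L].

**(6.1) Lemma.** *Let $V$ be a module over $\mathfrak g$ or $U_q(\mathfrak g)$, with raising generators $\mathsf e_i$. Let $\mathsf e_i',\mathsf e_i''$ be operators on $V\otimes W$ that differ from $\mathsf e_i\otimes1$ by terms with degrees in $\alpha_i-(Q_+\setminus0)$. Suppose that $\mathsf e_i''Z=Z\mathsf e_i'$ for all $i$.*

a) *If all degrees of $Z$ lie in $-Q_+\setminus0$, then $Z=0$.*

b) *If $\mathsf e_i',\mathsf e_i''$ depend holomorphically on parameters, and $Z$ is meromorphic and lower unitriangular, then $Z$ is holomorphic.*

*Proof.* a) Take a nonzero component of $Z$ of degree $-\beta$, with $\beta$ minimal. Comparing terms of degree $\alpha_i-\beta$ shows that it commutes with every $\mathsf e_i\otimes1$. Its matrix elements along $W$ are then singular vectors of weight $-\beta$ in the finite-dimensional module $\operatorname{End}V$. (In the quantum case $\mathsf e_i$ acts by $X\mapsto[\mathsf e_i,X]K_i^{-1}$.) This is impossible, since $-\beta$ is not dominant.

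b) Apply a) to the leading coefficient of a pole. ∎

By b) and (2.2), $R^-(s)$ is regular outside $\sigma(W)-\sigma(V)$. Hence $R(s)^{\pm1}$ is regular outside $\Lambda$. Likewise $\mathcal R^-(\zeta)$, acting on $\Gamma(V)\otimes\Gamma(W)$, is regular on the Riemann sphere outside $e^{2\pi\iota(\sigma(W)-\sigma(V))}$.

*Proof of Theorem 3.7.* The operator $J^0(s)$ is holomorphic and invertible at $s_0$. By (2.4) and the contour formula in Theorem 2.8, the action on $\Gamma(V(s)\otimes W)$ is holomorphic near $s_0$.

Let $\mathsf e_i''$ be the action of $X^+_{i,0}$ on this module, conjugated by $J^0(s)^{-1}$, and let $\mathsf e_i'=\Delta X^+_{i,0}$. The lower unitriangular operator $Z=J^0(s)^{-1}I(s)$ satisfies $\mathsf e_i''Z=Z\mathsf e_i'$. So $\mathsf e_i''$ has the form required in Lemma 6.1 for almost all $s$, and by continuity for all $s$ near $s_0$. By Lemma 6.1b, $Z$ is holomorphic, and $\det Z=1$. ∎

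Let $V\oplus W$ be generic. Put
$$
T_s(h)=T(h)\otimes1+1\otimes T(h)+s\,h\otimes1,\qquad \widetilde H(s)=R^-(s)H_{V(s)\otimes W}R^-(s)^{-1}.
$$
Since $T(h)$ acts on $V\otimes_sW$ as $T_s(h)$,
$$
\Theta(s):=\Psi_{V(s)\otimes W}R^-(s)^{-1}=R^-(s)^{-1}\widetilde H(s)e^{T_s(\mu)}.
$$
The recursion (3.3) becomes
$$
\big(\gamma(h)+\operatorname{ad}T_s(h)\big)\widetilde H_\gamma=\hbar\sum_{\alpha,k}\alpha(h)\,R^-(s)\Delta(x_\alpha^-x_\alpha^+)R^-(s)^{-1}\widetilde H_{\gamma-k\alpha}.\tag{6.2}
$$
We choose $h$ so that it also separates the weights of $V$.

**(6.3) Lemma.** a) *We have $e^{-\mu_1}R(s)\Theta(s)=\Theta(s-1)R^0(s)$. Equivalently,*
$$
R^+(s)R^0(s)\widetilde H(s)=e^{\mu_1}R^-(s-1)^{-1}\widetilde H(s-1)e^{-\mu_1}R^0(s).\tag{6.4}
$$
b) *If all $\operatorname{Re}\alpha_i(\mu)$ are large, then $\widetilde H(s)\to H_V\otimes H_W$ as $s\to\infty$ with $|\operatorname{Im}s|\ge|\operatorname{Re}s|$.*

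*Proof.* a) Assume that $s\notin L(V\oplus W)+\mathbb Q$. The operator $G=\Theta(s-1)^{-1}e^{-\mu_1}R(s)\Theta(s)$ does not depend on $\mu$. Translating $\mu$ by $2\pi\iota\omega$, for a coweight $\omega$, shows that $G$ commutes with $e^{2\pi\iota T_s(\omega)}$.

No two eigenvalues of $T_s(\omega)$ differ by a nonzero integer, so $G$ commutes with $T_s$. The eigenvalues of $T_s$ determine the weight of $V$, so $G$ has degree $0$. Hence (6.4) holds with $G$ in place of the last factor $R^0(s)$. Taking the part of degree $0$, and then the constant term of the series, gives $G=R^0(s)$.

b) On components of degree $0$, the operator on the left of (6.2) does not depend on $s$, and its inverse is $O(\gamma(h)^{-1})$. On the other components the inverse is $O((\gamma(h)+|s|)^{-1})$. So $\widetilde H_\gamma$ grows at most exponentially in $\gamma$, uniformly in $s$, and we may pass to the limit term by term. The components of nonzero degree tend to $0$. In the limit, those of degree $0$ satisfy the recursion for $H_V\otimes H_W$. ∎

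*Proof of Proposition 3.4.* We may assume that $V$ and $W$ are indecomposable. In a) put $M_b=V^{1+b}$ and $S_i=\sigma_i(V)$. In b) put $M_b=V(s_0+b)\otimes W$ and $S_i=(\sigma_i(V)+s_0)\cup\sigma_i(W)$. In both cases the sets $S_i$ are non-congruent.

Let $U$ be the simple module with a highest vector $u$, of weight $\lambda$, on which $\xi_i(v)$ acts by
$$
\eta_i(v)=\frac{v-w_i+d_i\hbar}{v-w_i}.
$$
Choose the $w_i$ linearly independent over $\mathbb Q$ modulo $\mathbb Q+L(M_0)+L(V)$, and in b) also modulo $L(W)$. In a), rescale $U$ together with $V$. By [GTL1], $\sigma(U)\subset\bigcup_i(w_i+\frac12\hbar\mathbb Z)$. It follows that $U\oplus M_b$ is generic for almost all $b$. Let $r(t)$ be the restriction of $R^0(t)$ to $u\otimes M_b$.

*Step 1: eigenvalues.* For a joint eigenvalue $\chi$ of the $\xi_{i,r}$, let $r_\chi(t)$ and $T_\chi(h)$ be the corresponding eigenvalues of $r(t)$ and $T(h)$. We claim that for any two joint eigenvalues $\chi,\chi'$ on $M_0$ there are integers $m_{i,c}$, $c\in S_i$, with
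$$
\frac{r_{\chi'}(t)}{r_\chi(t)}=\prod_{i,c}\eta_i(c-t)^{-m_{i,c}},\qquad T_{\chi'}(h)-T_\chi(h)=\sum_{i,c}m_{i,c}\,c\,\alpha_i(h).\tag{6.5}
$$
First consider $V$. Suppose that the block of $x_i^\pm(v)$ from the generalized eigenspace of $\chi$ to that of $\chi'$ has a pole at $c$, with leading coefficient $y$. By Theorem 2.3c and (2.2),
$$
r(t)\,y=\eta_i(c-t)^{\mp1}\,y\,r(t).
$$
By (2.1), $[T(h),y]=\pm c\,\alpha_i(h)y$. This gives (6.5) with the single nonzero exponent $m_{i,c}=\pm1$. In an indecomposable module any two eigenvalues are joined by a chain of such steps, so the claim holds for $V$ and $W$. On $V(s)\otimes W$ the eigenvalues of $r$ multiply and those of $T$ add. This follows from Theorem 2.3 for almost all $s$, and by continuity for $s_0$. The claim follows.

*Step 2: the highest column has no pole.* Let $F(t)=\sum F_\gamma(t)e^{-\gamma(\mu)}$ be the restriction to $u\otimes M_b$ of $\widetilde H(t)$ for the pair $(U,M_b)$. The recursion (6.2) involves only these columns, so $F_\gamma$ is rational in $t$ and $b$. By (6.4),
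$$
R^+(t)R^0(t)F(t)=e^{\mu_1-\lambda(\mu)}R^-(t-1)^{-1}F(t-1)\,r(t).
$$
Here $e^{\mu_1-\lambda(\mu)}$ is a polynomial in the $e^{-\alpha_i(\mu)}$ whose constant term is the projection onto $u\otimes M_b$.

Suppose that some $F_\gamma$ has a pole along $b=0$, and take $\gamma$ minimal. For almost all $t$, the operator on the left of (6.2) is invertible on the components of nonzero degree. So the leading coefficient of the pole is $u\otimes N(t)$, where $N(t)\in\operatorname{End}M_0$ is rational and nonzero, and
$$
\big(\gamma(h)+\operatorname{ad}T(h)\big)N(t)=0.
$$
Since $R^+$ fixes $u\otimes M_0$, the difference equation gives $r(t)N(t)=N(t-1)r(t)$.

Choose a basis in which all $\xi_{i,r}$ are upper triangular. Let $f(t)$ be the first nonzero entry in the last nonzero row of $N(t)$. Let $\chi'$ and $\chi$ be the eigenvalues attached to its row and column. Then
$$
\frac{r_{\chi'}(t)}{r_\chi(t)}=\frac{f(t-1)}{f(t)},\qquad T_\chi(h)-T_{\chi'}(h)=\gamma(h)>0 .
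$$
The divisor of $f(t-1)/f(t)$ has zero image in $\mathbb Z[\mathbb C/\mathbb Z]$. By (6.5) and the choice of the $w_i$, for each $i$ we get
$$
\sum_cm_{i,c}\big([c+d_i\hbar]-[c]\big)=0 .
$$
As $d_i\hbar$ has infinite order in $\mathbb C/\mathbb Z$, this forces $\sum_cm_{i,c}[c]=0$. As $S_i$ is non-congruent, all $m_{i,c}$ vanish. Then $\gamma(h)=0$, a contradiction.

*Step 3.* For large $t$, each $F_\gamma(t)$ is therefore holomorphic in a small fixed disc about $b=0$. As in Lemma 6.3b, it tends to $u\otimes(H_{M_b})_\gamma$ uniformly on the boundary circle as $t\to\infty$. By the maximum principle, $(H_{M_b})_\gamma$ is holomorphic in the disc. Only finitely many $\gamma$ make (3.3) singular, so the series converges uniformly near $b=0$. ∎

## 7. Computation of the transition functions

We repeatedly use the following form of Liouville's theorem, obtained by estimating Fourier coefficients.

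**(7.1) Lemma.** *Let $f(t)$ be entire and $1$-periodic, and let $e^{\nu t}f(t)$ be polynomially bounded in a vertical strip of width $1$. If $\operatorname{Im}\nu\notin2\pi\mathbb Z$, then $f=0$. If $\nu=0$, then $f$ is constant.*

### *Solutions of the reference system*

In this subsection $\tau$ is the identity and $E=E_\tau$. Put $\delta(s)=\min_m\operatorname{Re}(s_m-s_{m+1})$. Decompose an operator $X$ into components $X_\beta$, where $\beta=(\beta_1,\dots,\beta_n)$ and $X_\beta$ adds $\beta_m$ to the weight of $V_m$.

Fix integers $a_1>\dots>a_n>0$ such that $\sum a_m\beta_m\ne0$ for every nonzero $\beta$ that occurs. Put $\nu_\beta=\sum a_m\beta_m(\mu)$. Fix a finite subset of $Q\setminus0$ containing these sums, and the nonzero differences of weights, for all the modules used below. Call $\mu$ *good* if $\operatorname{Im}\gamma(\mu)\notin2\pi\mathbb Z$ for every $\gamma$ in this subset. The good points form a dense open subset of $D$, stable under real translations.

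**(7.2) Proposition.** *For good $\mu$, the reference system has a unique solution $\Phi^*$ that is holomorphic and equal to $(1+O(1/\delta))E$ in some tube $\delta>d$. It is meromorphic in $s$, holomorphic in $\mu$, and natural in the $V_m$. It is continuous in real $p$ when the $V_m$ are replaced by $V_m^p$.*

*Proof.* Put $\mu_a=\sum a_m\mu_m$. Composing the shifts (2.6) gives an equation
$$
\Phi(s-a)=e^{-\mu_a}(1+B(s))\Phi(s).
$$
Similarly $E(s-a)=e^{-\mu_a}(1+C(s))E(s)$. By (2.5), both $B$ and $C$ are $O(1/\delta)$, and both $B_0$ and $C$ equal
$$
\hbar\sum_{l<m}\frac{(a_l-a_m)\,\Omega_{\mathfrak h}^{lm}}{s_l-s_m}+O(\delta^{-2}).
$$
With $\Phi=\varphi E$, the equation reads
$$
e^{\nu_\beta}\varphi_\beta(s-a)-\varphi_\beta(s)=g_\beta(s),\qquad g=(1+B)\varphi(1+C)^{-1}-\varphi .
$$
Write $\varphi'=\varphi-\varphi_0$. Since $C$ commutes with $\varphi_0$,
$$
g=O(\delta^{-1})|\varphi|,\qquad g_0=O(\delta^{-2})|\varphi|+O(\delta^{-1})|\varphi'|.
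$$

For $\beta\ne0$ choose $\theta_\beta$ with $e^{\theta_\beta}=-e^{\nu_\beta}$ and $|\operatorname{Im}\theta_\beta|<\pi$. Consider the system
$$
\varphi_0(s)=1+\sum_{k\ge1}g_0(s+ka),\qquad
\varphi_\beta(s)=-\frac1{2\iota}\int_{\operatorname{Re}t=1/2}\frac{e^{-\theta_\beta t}g_\beta(s+ta)}{\sin\pi t}\,dt .
$$
The integral is Nörlund's summation formula. Taking the residue at $t=0$ shows that a bounded holomorphic solution of this system solves the difference equation.

Regard the system as a fixed point problem for $\psi=\varphi-1$, with the norm $\|\psi\|=\sup_{\delta>d}\delta|\psi|$. The inhomogeneous term has finite norm. The linear part $\mathcal T$ satisfies
$$
\|(\mathcal T\psi)'\|\le c\|\psi\|/d,\qquad \|(\mathcal T\psi)_0\|\le c\|\psi'\|+c\|\psi\|/d .
$$
So $\mathcal T^2$ is a contraction for large $d$. The iteration is natural in the $V_m$, and converges locally uniformly in $\mu$ and $p$.

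Given two solutions of the equation for the shift $a$ with the stated asymptotics, their ratio $X=E^{-1}(1+O(1/\delta))E$ is $a$-periodic. Lemma 7.1, applied on the lines $s+ta$, gives $X_\beta=0$ for $\beta\ne0$. Also $X_0=1+O(1/\delta)$ is periodic, so $X_0=1$. This proves uniqueness.

Applying any of the operators in (2.6) and shifting $s$ back produces another such solution. Hence $\Phi^*$ solves the whole system, which continues it meromorphically to $\mathbb C^n$. ∎

For $n=2$ write $\Phi_{V,W}(s)=\Phi^*(s,0)$.

**(7.3) Lemma.** *With $A,B$ as in (2.6), we have $\Phi^*(s)=\Phi_{A,B}(0)\big(\Phi^*(s_1,\dots,s_m)\otimes\Phi^*(s_{m+1},\dots,s_n)\big)$.*

*Proof.* Put $e=e_1+\dots+e_m$. Let $\delta'$ be the minimum defining $\delta$, with the $m$-th gap omitted, and assume that $\delta'$ is large. By (2.6), the function
$$
X=\Phi_{A,B}(t)^{-1}\Phi^*(s+te)
$$
is periodic in $t$. It is holomorphic for large $\operatorname{Re}t$, hence entire. By Lemma 7.1, it preserves the weight of $A$ and does not depend on $t$.

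Write $\Phi^*=\varphi E$ and let $t\to+\infty$. We get
$$
X=\lim_{t\to+\infty}[\varphi(s+te)]\,(E_A\otimes E_B).
$$
Here the brackets denote the part preserving the weight of $A$, and $E_A,E_B$ are the functions (4.1) for the two groups of factors.

Thus $X=(1+O(1/\delta'))(E_A\otimes E_B)$. The $R$-matrices linking the two groups tend to $1$, so $X$ solves the reference systems of both groups. The uniqueness argument of Proposition 7.2 now identifies $X$ with the stated tensor product. ∎

*Proof of Theorem 4.4.* The difference equation follows from Lemma 6.3a and the identity $J^0(s-1)=R^{0,*}(s)J^0(s)$. We show that $\widetilde\Phi=\Phi_{V,W}$ for good $\mu$. The asymptotics for the remaining $\mu$ are proved in the next subsection.

The ratio $X=\Phi_{V,W}^{-1}\widetilde\Phi$ is meromorphic and $1$-periodic. Every class in $\mathbb C/\mathbb Z$ has a representative $s_0$ with $s_0+k\notin L(V\oplus W)$ for all integers $k\ne0$. At such a point:

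- $I(s)$ is holomorphic, by Theorem 3.7;
- $\Psi_{V(s)\otimes W}$ is holomorphic, by Proposition 3.4b;
- $\Phi_{V,W}$ is holomorphic and invertible, because $R^*(s_0+k)^{\pm1}$ is regular for $k\ge1$.

Hence $X$ is entire.

By analyticity in $\mu$, we may assume that all $\operatorname{Re}\alpha_i(\mu)$ are large. Put $x=\operatorname{Im}\mu/2\pi$, and let $\operatorname{Im}s\to\pm\infty$ with $\operatorname{Re}s\in[\delta,\delta+1]$. Conjugation by $e^{s\mu_1}$ multiplies the part of $\mathcal R^-$ of degree $-\beta\ne0$ by a factor of size $|\zeta|^{-\beta(x)}$, where $\beta(x)>0$.

That part is bounded at $\zeta=\infty$, by Lemma 6.1. At $\zeta=0$ it is $O(\zeta^k)$ with $k>\beta(x)$, by Theorem 2.7b and the inequalities $\alpha(x)<1$. Therefore $e^{s\mu_1}\mathcal R^-(\zeta)e^{-s\mu_1}\to1$ exponentially fast in both directions.

By (2.5), $J^0(s)=(1+O(1/\delta))s^{-\hbar\Omega_{\mathfrak h}}$. Together with Lemma 6.3b this gives
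$$
\widetilde\Phi(s)=\Theta(s)J^0(s)\mathcal R^-(\zeta)(\Psi_V\otimes\Psi_W)^{-1}=\big(1+O(1/\delta)+o(1)\big)s^{-\hbar\Omega_{\mathfrak h}}e^{s\mu_1}.
$$
By Lemma 7.1, $X$ is a constant of degree $0$. It equals $1+O(1/\delta)$ for every large $\delta$, so $X=1$. ∎

*Proof of Corollary 3.8.* For modules in $\mathcal C_\Pi$, Theorem 3.7 applies with $s_0=0$. It remains to check associativity.

For three modules whose sum is generic, the two composites of maps (3.6) agree. Indeed, by Theorem 4.4 and Lemma 7.3, both equal
$$
\Psi_{V_1(s_1)\otimes V_2(s_2)\otimes V_3(s_3)}^{-1}\,\Phi^*(s)\,(\Psi_{V_1}\otimes\Psi_{V_2}\otimes\Psi_{V_3}).
$$
By continuity in $p$, they agree for modules in $\mathcal C_\Pi$ and almost all $s$. The proof of Theorem 3.7 allows parameters, so every factor is holomorphic at $s=0$, and we may set $s=0$. ∎

### *Asymptotic solutions in all zones*

*Proof of Theorem 4.2.* Write $V(s)=V_1(s_1)\otimes\dots\otimes V_n(s_n)$. For good $\mu,\mu'$,
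$$
\Phi^*(s;\mu)=P_{V(s)}(\mu,\mu')\,\Phi^*(s;\mu')\,\bigotimes_mP_{V_m}(\mu',\mu).\tag{7.4}
$$
For $n=2$ and generic modules this follows from $\widetilde\Phi=\Phi_{V,W}$. It extends to all modules by continuity in $p$, and to all $n$ by Lemma 7.3. Formula (7.4) continues $\Phi^*$ holomorphically to all $\mu\in D$.

To obtain the asymptotics at an arbitrary $\mu\in D$, choose a good point $\mu'=\mu+\iota h$ with $h$ real and regular. Along the segment $\mu'-\iota\rho h$, $0\le\rho\le1$, factor out the transport $\bigotimes_m P_{V_m(s_m)}$. This transport and its inverse are bounded when $\operatorname{Im}s$ is bounded.

By (3.2), the coefficients of the remaining differential equation are fixed smooth functions of $\rho$ multiplied by $e^{\pm\iota\rho(s_l-s_m)\alpha(h)}$. They are bounded, and their primitives are $O(1/\delta)$. Integration by parts gives
$$
P_{V(s)}(\mu,\mu')=(1+O(1/\delta))\bigotimes_mP_{V_m(s_m)}(\mu,\mu').
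$$
Hence $\Phi^*=(1+O(1/\delta))E$ for all $\mu\in D$, provided $\operatorname{Im}s$ is bounded.

Next we pass to cases (U) and (N). For every ordered pair $l\ne m$ write $R_{lm}=c_{lm}R^*_{V_l,V_m}$. The factor $c_{lm}(s)$ commutes with $Y\otimes Y$. In case (N) it is a scalar. In case (U) it is $1$ or a ratio of the two factors $R^0$. Such a ratio commutes with (2.2) and with its opposite; separating degrees shows that it commutes with each $x_i^\pm(u)\otimes1$ and $1\otimes x_i^\pm(u)$.

Along the positive real direction, $c_{lm}=1+\omega_{lm}/s+O(s^{-2})$. Here $\omega_{lm}=0$ in case (U), and $\omega_{lm}=-\hbar(\lambda_l,\lambda_m)$ in case (N). Put
$$
\kappa_{lm}(s)=\lim_NN^{-\omega_{lm}}\prod_{k=1}^Nc_{lm}(s+k)=(1+o(1))\,s^{-\omega_{lm}} .
$$
Let $\Phi^{*,\tau}$ be the reference solution for the factors taken in the order $\tau$. Then
$$
\Phi^\tau=\Phi^{*,\tau}\prod_{j<k}\kappa_{\tau_j\tau_k}(s_{\tau_j}-s_{\tau_k})
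$$
solves (1.1) written for that order.

By the Yang–Baxter equation, multiplication by $R_{lm}(s_l-s_m)$, with $l=\tau_j$ and $m=\tau_{j+1}$, takes solutions for the order $\tau$ to solutions for the order $\tau'$. Let $R_\tau$ be the product of such factors leading from the standard order to $\tau$. It tends to $1$ in the zone $\tau$. So $\Phi_\tau=R_\tau^{-1}\Phi^\tau$ has the required asymptotics.

For uniqueness we use the dependence on $\mu$, as in [TV, §6]. Relabel the factors so that $\tau$ is the identity. The ratio $X$ of two such solutions is periodic, and $EXE^{-1}\to1$ along $s+ka$ as $k\to\infty$. For $\beta\ne0$ this forces $X_\beta=0$ on the nonempty open set where $\operatorname{Re}\nu_\beta>0$, hence for all $\mu$. It also forces $X_0=1$. ∎

### *Transition functions*

Apply Lemma 7.3 twice to isolate the neighbouring factors $V=V_l$ and $W=V_m$. The remaining operators depend naturally on the module $V(s_l)\otimes W(s_m)$, so $R^*_{V,W}$ passes through them. With $s=s_l-s_m$ we obtain
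$$
\Phi_{\tau'}^{-1}\Phi_\tau=S(s):=\kappa_{ml}(-s)^{-1}c_{lm}(s)\kappa_{lm}(s)\,S^*(s),
$$
where
$$
S^*(s)=\big(\Phi^*_{W,V}(0,s)\big)_{21}^{-1}\,R^*(s)\,\Phi^*_{V,W}(s,0).
$$
Here $\Phi^*_{V,W}$ is the reference solution for the pair $(V,W)$.

Suppose that $V\oplus W$ is generic, and put $\Psi=\Psi_V\otimes\Psi_W$. Theorem 4.4 gives
$$
\begin{aligned}
\Psi^{-1}S^*(s)\Psi&=I_{21}(-s)^{-1}R^*(s)I(s)\\
&=\mathcal R^-_{21}(\zeta^{-1})^{-1}\cdot J^0_{21}(-s)^{-1}R^{0,*}(s)J^0(s)\cdot\mathcal R^-(\zeta).
\end{aligned}\tag{7.5}
$$
The first line shows that this operator intertwines the coproduct on $\Gamma(V)(\zeta)\otimes\Gamma(W)$ with its opposite.

*Proof of Theorem 3.5.* For non-congruent $V$ the theorem follows from Proposition 3.4a and the continuity of $\Gamma(V^p)$.

Let $V,W$ be arbitrary and $\mu$ good. Choose a horizontal line $\operatorname{Im}s=y$ avoiding $\Lambda$, with $y$ large. On this line, the function $S^*$ for $(V^p,W^p)$ is continuous in $(s,p)$ for real $p$ near $1$.

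For almost all $p$, formula (7.5) gives the block Gauss decomposition of $S^*$. The determinants of its diagonal blocks are those of the middle factor in (7.5), and have nonzero limits as $p\to1$. So the lower factor $\Psi\,\mathcal R^-(\zeta)\Psi^{-1}$ converges uniformly on the circle $|\zeta|=e^{-2\pi y}$. It is holomorphic inside this circle, so its Taylor coefficients converge. By Theorem 2.7b, the operators
$$
\Psi\,(X^-_{i,k}\otimes X^+_{i,-k})\,\Psi^{-1},\qquad k\ge1,
$$
converge.

Now take one of the two modules to be a fundamental module $U$ with $\sigma(U)\subset\frac12\hbar\mathbb Z$. It is non-congruent, and every $X^\pm_{i,k}$ acts on $\Gamma(U)$ by a nonzero operator. Using the pairs $(V,U)$ and $(U,V)$, we see that the transported operators $X^-_{i,k}$ and $X^+_{i,-k}$ on $V$ converge for $k\ge1$.

The commutators $[X^+_{i,-1},X^-_{i,2}]$ and $[X^+_{i,-2},X^-_{i,1}]$ give the Cartan generators of loop degree $\pm1$. Commutators with these give all $X^\pm_{i,k}$. So every generator converges. The defining relations and functoriality pass to the limit. Transport by $P_V$ extends the result to all $\mu\in D$. ∎

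*Proof of Theorem 4.3.* First let $V\oplus W$ be generic. Then $\Psi^{-1}S\Psi$ is an intertwiner.

In case (U), its diagonal Gauss factor is $\lim_N\prod_{|k|\le N}R^0_{lm}(s+k)$. This equals $\mathcal R^0(\zeta)$ by Theorem 2.8d. Hence $\Psi^{-1}S\Psi\,\mathcal R^{-1}$ is an upper unitriangular automorphism for the opposite coproduct. After the flip, Lemma 6.1a shows that it equals $1$.

In case (N), $S$ fixes the product of highest vectors. For almost all $\zeta$ this vector generates the tensor product of the simple modules $\Gamma(V)(\zeta)$ and $\Gamma(W)$ [C]. So $\Psi^{-1}S\Psi$ is the normalized $R$-matrix. Thus $S=\mathcal R_{lm}(\zeta)$ in both cases.

For arbitrary $V,W$, apply this to $V^p,W^p$ for almost all real $p$ near $1$. The functions $R_{lm}(s)^{\pm1}$ are regular for $\operatorname{Im}s\ge y$, with $y$ independent of $p$. Hence $S$ is holomorphic in a fixed disc $|\zeta|\le e^{-2\pi y}$. It converges uniformly on the boundary as $p\to1$, so its Taylor coefficients converge. By Theorems 2.7 and 3.5, their limits are the coefficients of $\mathcal R_{lm}$ on $V^q\otimes W^q$. ∎

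### *The case $\mu=0$*

*Proof of Theorem 4.5.* Fix $\mu^\circ\in D$ such that $\rho\mu^\circ$ is good for all small $\rho>0$. On the segment $\rho\mu^\circ$, $0<\rho\le1$, the system (3.1) for $V(s)$ has a regular singularity at $\rho=0$. Its residue is $-\hbar\mathcal C$, where $\mathcal C=\sum_{\alpha>0}x_\alpha^-x_\alpha^+$.

The operator $\mathcal C$ is diagonalizable with rational eigenvalues, and $\hbar\notin\mathbb Q$. So there is a unique solution $G_s(\rho)\rho^{-\hbar\mathcal C}$ with $G_s$ holomorphic at $\rho=0$ and $G_s(0)=1$. It is entire in $s$. Majorizing the recursion for its Taylor coefficients gives $|G_s(\rho)^{\pm1}|\le c\,e^{c\rho|s|}$ for small $\rho$. Put
$$
\Phi_\tau^0(s)=\rho^{\hbar\mathcal C}G_s(\rho)^{-1}\,\Phi_\tau(s;\rho\mu^\circ)\bigotimes_mP_{V_m}(\rho\mu^\circ,\mu^\circ).
$$
By (7.4), this does not depend on $\rho$.

The qKZ operators take solutions of (3.1) to solutions. They are holomorphic at $\rho=0$, where they commute with $\mathcal C$. By the uniqueness of $G_s$, the function $\Phi_\tau^0$ solves (1.1) with $\mu=0$. Its transition functions are those of Theorem 4.3 at $\mu^\circ$. A constant right factor $\bigotimes_m P_{V_m}$ moves $\mu^\circ$ to any other point of $D$.

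It remains to prove the asymptotics. Along the rays in question, $R_\tau$ has an expansion in $1/t$, and so does each $\kappa_{lm}$ after removing its scalar power of $t$. So it suffices to treat the solution $\Phi^0$ obtained in the same way from $\Phi^*$. Taking $\rho$ small and using Proposition 7.2, we find for every $\varepsilon>0$ a tube $\delta>d$ in which $\Phi^0$ is holomorphic and $O(e^{\varepsilon|s|})$.

Along $b+ta$, the equation for the shift $a$ has coefficient $1+\hbar\Omega^{\rm tot}/t+\cdots$. The operator $\Omega^{\rm tot}$ is diagonalizable with rational eigenvalues. So there is a unique formal solution $(1+\sum f_k(b)t^{-k})t^{-\hbar\Omega^{\rm tot}}$, and the $f_k$ are polynomials in $b$. Let $F_N(b,t)$ be its truncation at order $N$.

Consecutive values of $F_N(b,t)^{-1}\Phi^0(b+ta)$ differ by a left factor
$$
1+O\big((1+|b|)^{k_N}t^{k_0-N}\big),\qquad t\ge c\,(1+|b|)^{k_N},
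$$
where $k_0$ does not depend on $N$. For large $N$, these values therefore converge to an invertible entire function $C_a(b)$ that is independent of $N$. This gives the stated expansion, with $C_a(b)$ in place of $C_a$.

The qKZ operators carry the formal solution at $b$ to the formal solution at $b-e_m$. So $C_a(b)$ is $\mathbb Z^n$-periodic. Now let $\operatorname{Re}b$ be bounded. The coefficient of the equation and its inverse are $1+O(1/\delta)$ in the tube. Moving from a fixed $t$ to $t\asymp(1+|b|)^{k_N}$ therefore costs only a power of $1+|b|$. It follows that $C_a(b)=O(e^{2\varepsilon|b|})$. Estimating Fourier coefficients shows that $C_a(b)$ is constant.

Finally, let $\Phi^0_\tau X$ be another solution with such expansions, and let $C_a'$ be its constant. Then $X$ is periodic, and
$$
t^{-\hbar\Omega^{\rm tot}}\,C_aX(b)\,(C_a')^{-1}\,t^{\hbar\Omega^{\rm tot}}
$$
has an expansion in integer powers of $1/t$ with leading term $1$. No nonzero eigenvalue of $\hbar\operatorname{ad}\Omega^{\rm tot}$ is an integer, so $X(b)=C_a^{-1}C_a'$. ∎
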